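\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Six exceptional Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, with finitely many exceptions, a one-cusped orientable hyperbolic
$3$--manifold has at most six non-hyperbolic Dehn fillings. The number six is
best possible.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Thurston \cite{Th}, only finitely many Dehn fillings of a
one-cusped hyperbolic $3$--manifold fail to be hyperbolic. These fillings, and
their slopes, are called \emph{exceptional}. Agol \cite{A1} and Lackenby
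\cite{L} showed that exceptional slopes have length at most $6$. It follows that
there are at most $12$ of them, with intersection numbers at most $10$. Lackenby
and Meyerhoff \cite{LM} lowered these bounds to $10$ and $8$. Agol \cite{A2}
showed that for all but finitely many manifolds they may be replaced by $8$ and
$5$. Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite{GH} proved that only
the figure-eight knot complement has more than $8$ exceptional slopes. On the
other side, infinitely many manifolds have $6$ exceptional slopes \cite{MP}, and
it has been conjectured that only finitely many have more; see
\cite[Problem 1.77]{K} and \cite[\S1]{A2}.

We will prove this conjecture (Theorem \ref{six}). The main step is Theorem
\ref{normalized}: once the volume exceeds an explicit constant, each exceptional
slope has length less than twice the square root of the cusp area. Two
exceptional slopes then have intersection number at most $3$, where the previous
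bound for large volume was $5$. Manifolds of bounded volume are handled by the
results of Gordon and Wu \cite{GW} and Lee \cite{Lee} on manifolds with several
cusps.

The outline follows \cite{A2}. There Agol uses the paradoxical decompositions of
\cite{ACCS} to show that the cusp area is asymptotically at least $2\pi$ when
the volume is large. That estimate uses only the shortest arc from the cusp to
itself. We will use the three shortest arcs, although they may satisfy
relations. The new point is that in large volume every short relation contains
one of a few fixed pairs of arcs, so that all of them can be broken at a
controlled cost in area. If the second and third arcs are short, this makes the
cusp larger. If they are long, it makes exceptional slopes shorter. Playing these
two effects against each other is an idea of \cite{LM}. No computer calculation
is needed for the new estimates.

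\section{Definitions}

Throughout, $N=\HH^3/\Gamma$ is an orientable hyperbolic $3$--manifold of finite
volume with one cusp, $C$ is its maximal horocusp, and $A=\area(\partial C)$. For
a slope $\alpha$, we write $l(\alpha)$ for its length on $\partial C$ and
$N(\alpha)$ for the filled manifold. The intersection number of two slopes is
$\Delta(\alpha,\beta)$.

In the upper half-space model, arrange that the set $B$ of points of height
greater than $1$ covers $C$, and let $P\cong\ZZ^2$ be its stabilizer. By a
\emph{horoball} we mean a $\Gamma$--translate of $B$. We identify $\gamma B$ with
the first column of $\gamma$, a vector in $\CC^2$ defined up to sign. The
horoball $v=(v_1,v_2)\ne B$ has center $v_1/v_2$ and euclidean diameter
$|v_2|^{-2}$. For distinct horoballs put
\[
\lambda(u,v)=|\det(u,v)|=e^{\operatorname{dist}(u,v)/2}\ge1 .
\]
If $u,v$ have diameters $d,d'$, their centers are at distance
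$\lambda(u,v)\sqrt{dd'}$. These formulas remain true after the whole picture is
moved by an isometry.

A \emph{type} is a $\Gamma$--orbit of unordered pairs of distinct horoballs.
Number the types so that their values of $\lambda$ are $1=e_1\le e_2\le\cdots$.
Let $k\in\{1,2,3\}$ be the number of indices $j\le3$ with $e_j<\sqrt2$. Let
$\Lambda$ be the graph whose vertices are the horoballs and whose edges are the
pairs of types $1,\dots,k$. Since $\Gamma$ is torsion-free, it acts freely on the
edges. A \emph{cycle} in a graph is an embedded closed path.

Call $N$ \emph{$n$--sparse} if there are edges $f_1,\dots,f_k$ of $\Lambda$, with
$f_j$ of type $j$, such that every cycle of length at most $n$ contains both
$\gamma f_i$ and $\gamma f_j$, for some $\gamma\in\Gamma$ and some $i\ne j$. In
particular, no such cycle has all its edges of one type.

We will use geometrization, the compact core theorem and other standard facts
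about $3$--manifolds without further comment.

\section{Essential surfaces}

In this section we attach a singular surface to each exceptional slope. Spheres
and disks were treated in \cite{A1}, and we adapt that argument to tori.
Similar statements are used in \cite{L} and \cite{HP}.

\begin{lemma}[Essential punctured surfaces]\label{surface}
If $\alpha$ is exceptional, there are a connected punctured surface $F$, with
$m=-\chi(F)>0$, and a proper map $f\colon F\to N$ such that:
\begin{enumerate}
\item every puncture maps to a non-trivial peripheral class, and at least $m$
punctures map to multiples of $\alpha$;
\item if $a$ is an essential simple arc between punctures, then each lift of
$f(a)$ runs between distinct horoballs.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N(\alpha)=M\cup V$, where $M$ is a compact core of $N$ and $V$ is a solid
torus. Suppose that $\pi_2N(\alpha)\ne0$, or that the core of $V$ has finite
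order. Then \cite[Lemma 3.1 and the proof of Theorem 6.2]{A1} gives a map of a
sphere with $m+2\ge3$ punctures which is incompressible and
$\partial$--incompressible along simple curves and arcs, and in which all
punctures but at most one map to multiples of $\alpha$. This is what we want.

Otherwise $\pi_1V$ injects, and by geometrization there is a $\pi_1$--injective
map $f$ of a torus $S$ into $N(\alpha)$. Consider all such maps together with a
subsurface $Z\subset S$, made of disjoint disks (\emph{dots}) and essential
annuli, such that $f(Z)\subset V$ and $f(\overline{S\setminus Z})\subset M$. They
exist by transversality. Choose one with the fewest dots. There is at least one
dot. For tori and annuli in $M$ are peripheral, so without dots $f$ would be
homotopic into $V$.

Let $F$ be a component of $S\setminus Z$ adjacent to a dot. It is a torus or an
annulus with $m\ge1$ dots removed, so $\chi(F)=-m$. The boundary of a dot maps to
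a multiple of $\alpha$. This multiple is non-zero, or else we could redefine $f$
on the dot to lie in $\partial M$ and remove it from $Z$. Extending the ends of
$F$ into the cusp gives (1).

Suppose an arc $a$ violates (2). Homotope $f$ so that a neighborhood of $a$ maps
into $\partial M$, add this neighborhood to $Z$, and let $Z'$ be the component
containing it. The boundary of any disk component of $S\setminus Z'$ is
null-homotopic in $N(\alpha)$, hence in $V$. Redefine $f$ on these disks to map
into $V$, and add them to $Z'$. The map on $\pi_1S$ is unchanged, so $Z'\ne S$,
and $Z'$ is now a disk or an essential annulus.

We check that the number of dots has dropped. If $a$ joins a dot to another
component of $Z$, the two have merged. If $a$ joins a dot to itself, that dot
has either become an annulus or absorbed another dot. If $a$ meets no dot, then
the complement of $a$ and the annuli has a disk component containing a dot, and
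this has been absorbed. Each case contradicts our choice.
\end{proof}

\section{Leading terms}

This section is algebraic, and will supply the edges $f_j$. The induction is in
the spirit of Howie's towers \cite{H}. The idea of breaking cycles at their
leading edges is related to Mineyev's proof of the Hanna Neumann conjecture
\cite{Mi}.

Let $H$ be \emph{locally indicable}, meaning that every non-trivial finitely
generated subgroup maps onto $\ZZ$. By a theorem of Jaikin-Zapirain and
L\'opez-\'Alvarez \cite[Corollary 1.4]{JL}, $\QQ H$ embeds in a
\emph{Hughes-free} division ring $D$. This means the following. For $L\le H$, let
$D_L$ be the division subring generated by $\QQ L$. If $L$ is finitely generated,
$\phi\colon L\to\ZZ$ is onto with kernel $L_0$, and $\phi(t)=1$, then the sum
$\sum_{d\in\ZZ}D_{L_0}t^d$ is direct. This sum is then a skew Laurent polynomial
ring, so it is an Ore domain, and $D_L$ is its ring of fractions.

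\begin{lemma}[Leading terms]\label{leading}
Let $(x_{rj})$ be a finite matrix over $\ZZ H$ with no zero row. Suppose there
are non-zero $\theta_j\in D$ with $\sum_jx_{rj}\theta_j=0$ for all $r$. Then there
are $s_j\in H$ such that, for every $r$, we have $hs_i\in\supp x_{ri}$ and
$hs_j\in\supp x_{rj}$ for some $h\in H$ and some $i\ne j$.
\end{lemma}

\begin{proof}
We induct on the total size of the supports. Form a bipartite graph on the rows
and columns, with an edge labeled $h$ from $r$ to $j$ for each
$h\in\supp x_{rj}$. We may assume it is connected. Neither the hypothesis nor the
conclusion is affected if a row is multiplied on the left, or a column on the
right, by an element of $H$. So we may assume that the labels on a spanning tree
are trivial. Let $L$ be the group generated by all the labels. Each row has at
least two non-zero entries, so if $L$ is trivial we may take all $s_j=1$.

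Otherwise, choose $\phi\colon L\to\ZZ$ onto. Since $D_L$ is infinite, some left
$D_L$--linear map $D\to D_L$ is non-zero on every $\theta_j$. Applying it and
clearing denominators on the right, we may assume that
$\theta_j\in\bigoplus_dD_{L_0}t^d$. Let $\theta_j^+$ be the top term of
$\theta_j$, and $d_j$ its degree. Let $m_r$ be the maximum of $\phi(h)+d_j$ over
all $j$ and all $h\in\supp x_{rj}$. Delete from row $r$ the terms where this
maximum is not attained, and call the result $(x^+_{rj})$. It has no zero row,
and the part of degree $m_r$ of the $r$th equation is
$\sum_jx^+_{rj}\theta_j^+=0$.

Some term has been deleted. If not, $\phi(h)=m_r-d_j$ on every edge. The spanning
tree then forces all the $m_r$ and $d_j$ to be equal, so $\phi=0$, which is
false. By induction the conclusion holds for $(x^+_{rj})$, and hence for
$(x_{rj})$.
\end{proof}

Now suppose $\ZZ^2\cong P\le H$ and $g_1,\dots,g_k\in H$. Let $\widetilde\Lambda$
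be the graph with vertex set $H/P$ and with an edge $(h,j)$ from $hP$ to $hg_jP$
for each $h\in H$ and $j\le k$. We call $j$ the type of this edge. For
$J\subset\{1,\dots,k\}$ put $H_J=\langle P,g_j:j\in J\rangle$.

\begin{lemma}[Marking cycles]\label{marking}
Suppose that for each non-empty $J$, the group $H_J$ is the fundamental group of
a finite aspherical $2$--complex of negative Euler characteristic. Given finitely
many cycles in $\widetilde\Lambda$, there are $s_1,\dots,s_k\in H$ such that each
of these cycles contains $(hs_i,i)$ and $(hs_j,j)$, for some $h\in H$ and some
$i\ne j$.
\end{lemma}

\begin{proof}
We show by induction on $|J|$ that elements $s_j$, $j\in J$, can be chosen which
work for those given cycles whose types all lie in $J$. There is nothing to prove
if $J$ is empty.

Let $H_J$ act on $D$ by left multiplication. Counting dimensions over $D$ in the
cochain complex of the $2$--complex gives $\dim H^1(H_J;D)\ge-\chi(H_J)>0$. Let
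$b$ be a cocycle which is not a coboundary. Fix $1\ne p\in P$. For $p'\in P$,
commutativity gives $b(p')=(p'-1)(p-1)^{-1}b(p)$. So after subtracting a
coboundary, $b$ vanishes on $P$. Then the elements $\theta_j=b(g_j)$, $j\in J$,
are not all zero. Moreover $b$ is a function on $H_J/P$, and it changes by
$h\theta_j$ along the edge $(h,j)$.

Translate each cycle with types in $J$ so that it passes through the vertex $P$.
As a $1$--chain it is then $\sum_jx_j\cdot(1,j)$ with $x_j\in\ZZ H_J$. Summing
the changes in $b$ gives $\sum_jx_j\theta_j=0$. Let
$J'=\{j\in J:\theta_j\ne0\}$. Apply Lemma \ref{leading} to the rows
$(x_j)_{j\in J'}$ of the cycles which use some type in $J'$. This gives elements
$s_j$, $j\in J'$, which work for those cycles. The other cycles have types in
$J\setminus J'$, and are covered by induction.
\end{proof}

\section{Large volume}

Next we show that large volume implies sparseness. The short cycles can be
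spanned by disks of bounded total area, so these disks miss a substantial part of
$N$. Agol \cite[\S5]{A2} argued this way with a single relation.

\begin{theorem}[Large manifolds are sparse]\label{sparse}
If $n\ge3$ and $\vol(N)>(6n)^{2n}$, then $N$ is $n$--sparse.
\end{theorem}

\begin{proof}
First we count the cycles of length at most $n$. Let $u,v,w$ be consecutive
vertices of one, and move $v$ to $B$. The other horoballs have diameter at most
$1$, so adjacent ones have centers less than $\sqrt2$ apart. Going around the
rest of the cycle, we see that the center of $w$ is within $\sqrt2\,n$ of the
center of $u$. The neighbors of $B$ have diameter greater than $1/2$, so their
centers are more than $1/2$ apart. Thus, given $u$ and $v$, there are at most
$(4\sqrt2\,n+1)^2\le(6n)^2$ choices for $w$. There are at most $6$ orbits of
oriented edges. So there are at most $6(6n)^{2r-4}$ orbits of cycles of length
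$r\le n$.

Span one cycle from each orbit by a fan of geodesic ideal triangles, with
vertices at the centers of its horoballs. The total number $\tau$ of triangles is
at most $6n^2(6n)^{2n-4}$, so $\vol(N)>\pi\tau+1$. Let $a_j$ be the geodesic in
$N$ determined by type $j\le k$. Remove from $N$ a horocusp with boundary $T$ of
area at most $1$, so small that it meets the triangles and the $a_j$ only in
their ends. Let $M$ be the remaining compact manifold. Let $K\subset M$ be the
union of $T$ with the truncated triangles and the truncated $a_j$.

Suppose that a component $U$ of $M\setminus K$ has abelian image in $\Gamma$.
This image fixes a point at infinity. The unit vector field pointing away from
that point has divergence $2$ and descends to $U$, so
$\vol(U)\le\frac12\area(\partial U)$. If this held for all components, we would
get $\vol(M)\le\pi\tau+\frac12\area(T)$, and so $\vol(N)\le\pi\tau+1$. Therefore
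$M\setminus K$ contains an embedded wedge of two circles $W$ with non-abelian
image in $\Gamma$. Let $X\supset K$ be the complement in $M$ of a thin open
regular neighborhood of $W$. Then $\partial X=T\cup\Sigma$, where $\Sigma$ has
genus two. Put $H=\pi_1X$, and identify $\pi_1T$ with $P$.

No ball in $M$ contains $W$, so $X$ is irreducible. Hence every non-trivial
finitely generated subgroup of $H$ is the fundamental group of a compact
orientable aspherical $3$--manifold with non-empty boundary and no boundary
spheres. Such a manifold collapses to a $2$--complex, and has $\chi\le0$ and
$b_1\ge1$. In particular $H$ is locally indicable.

Each arc $a_j$, closed up in $T$, gives an element $g_j\in H$. The graph
$\widetilde\Lambda$ of the last section records the lifts of $T$ and of the $a_j$
to the universal cover of $X$. It maps to $\Lambda$, preserving types and
equivariantly with respect to $H\to\Gamma$. The spanning disks lie in $X$ and
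lift to its universal cover. So there is a finite set of cycles of
$\widetilde\Lambda$ whose images represent all orbits of cycles of length at most
$n$ in $\Lambda$. If Lemma \ref{marking} applies, the images $f_j$ of the edges
$(s_j,j)$ show that $N$ is $n$--sparse. It remains to check that $\chi(H_J)<0$
for non-empty $J$.

An embedded torus in $M$ is parallel to $T$, bounds a solid torus, or bounds a
region inside a ball. In each case the region it cuts off misses $W$. So an
incompressible torus of $X$ which is not parallel to $T$ is of the third kind.
Its fundamental group dies in $\Gamma$, and it has $T$ and $\Sigma$ on the same
side. Cut $X$ along a maximal family of disjoint non-parallel such tori, and let
$X_0$ be the piece containing $T$ and $\Sigma$. By Thurston's hyperbolization
theorem, $\pi_1X_0$ is a Kleinian group of infinite covolume, in which $P$ is a
maximal abelian subgroup. Its finitely generated non-abelian subgroups have
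$\chi<0$, since one whose core is bounded by tori would have finite covolume.

Let $H_J$ act on the Bass--Serre tree of this decomposition. Since $P$ injects
into $\Gamma$, it meets every edge group trivially. So $P$ fixes exactly one
vertex $x_0$, which corresponds to $X_0$ and lies in the minimal
$H_J$--invariant subtree. This subtree expresses $H_J$ as a finite graph of
finitely generated groups.

If one of its edge groups is trivial, then $H_J$ is a free product of two
non-trivial groups, and $\chi(H_J)\le-1$. Otherwise its edge groups are $\ZZ$ or
$\ZZ^2$, and $\chi(H_J)$ is the sum of the Euler characteristics of its vertex
groups, each of which is at most $0$. The group at $x_0$ is either $H_J$, or
contains both $P$ and an edge group. In both cases it is larger than $P$, so it
is non-abelian. Hence $\chi(H_J)<0$.
\end{proof}

\section{Slope length shrinks}

In the extreme case of the $6$--theorem, a pleated surface is triangulated by
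$3m$ arcs joining tangent horoballs. In a sparse manifold, only about a third of
the arcs can have any one short type. This leads to a better bound. A bound in
terms of $e_2$ alone, valid without sparseness, is given in \cite{LM}.

\begin{theorem}[Bounding slope length]\label{length}
Let $N$ be $n$--sparse, and let $1\le y\le z\le\sqrt2$ with $y\le e_2$ and
$z\le e_3$. Then every exceptional slope $\alpha$ satisfies
\[
l(\alpha)\le\frac{2(1+y^2+z^2)}{yz}+\frac{72}{n}.
\]
\end{theorem}

\begin{proof}
Take $f\colon F\to N$ from Lemma \ref{surface}. By (2), we can straighten $f$ on
an ideal triangulation of $F$. This makes $f$ a pleated map, and gives $F$ a
complete hyperbolic metric of area $2\pi m$. Let $C'$ be the horocusp at depth
$d$ in $C$. For large $d$, the ends of $f^{-1}(C')$ are disjoint horocusps of
$F$. Their boundaries map into $\partial C'$ preserving length. Let $\ell$ be
$e^d$ times their total length. By (1), $\ell\ge m\,l(\alpha)$.

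For a simple geodesic $a$ between punctures, put $\lambda_a=e^{\delta/2-d}$, where
$\delta$ is the length of $a$ outside these horocusps. By (2), $f(a)$ has a type
$j$. Since $f$ does not increase distances, $\lambda_a\ge e_j$.

Consider the Voronoi decomposition of $F$ with respect to the horocusps. The
arcs dual to its edges cut $F$ into ideal polygons \cite{BE}. Let $\sigma$ be a
Voronoi edge with dual arc $a$. Lift to the upper half-plane so that the horocusp
on one side of $\sigma$ is bounded by the line at height $e^d$. Then $\sigma$ is
an arc of a semicircle of radius $1/\lambda_a$. Let $2\psi_a\le\pi$ be the angle
it subtends at the center. The region above $\sigma$ has hyperbolic area
$2\psi_a$. Its euclidean width, which is its contribution to $\ell$, is at most
the chord $2\sin\psi_a/\lambda_a$. The same holds on the other side of $\sigma$.
Complete the dual arcs to a geodesic ideal triangulation, putting $\psi_a=0$ on
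the added arcs. Summing over its $3m$ arcs,
\[
\sum_a\psi_a=\frac{\pi m}{2},\qquad \ell\le\sum_a\frac{4\sin\psi_a}{\lambda_a}.
\]

Fix $j\le k$, and cut $F$ along the $E$ arcs of type $j$. The result has Euler
characteristic $E-m$, so at least $E-m$ of its components are ideal polygons. Any
two vertices of such a polygon are joined by a side or a diagonal. By (2), the
vertices therefore lift to distinct horoballs, and the boundary gives a cycle in
$\Lambda$ with all edges of type $j$. So the polygon has more than $n$ sides.
There are $2E\le6m$ sides in all, and thus $E\le m+6m/n$.

An arc with $\lambda_a<y$ has type $1$. An arc with $\lambda_a<z$ has type
$j\le\min(2,k)$. Sort the arcs by increasing $\lambda_a$ into three blocks of $m$
arcs. Then $\lambda_a\ge1,y,z$ in the first, second and third blocks
respectively, apart from at most $18m/n$ arcs. Each of those contributes at most
$4$. Let $\Psi_i$ be the mean of $\psi_a$ over the $i$th block, so that
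$\Psi_1+\Psi_2+\Psi_3=\pi/2$. By concavity of the sine,
\[
l(\alpha)\le4\Big(\sin\Psi_1+\frac{\sin\Psi_2}{y}+\frac{\sin\Psi_3}{z}\Big)
+\frac{72}{n}.
\]
The angles $\pi/2+\Psi_i$ sum to $2\pi$. So there are plane vectors of lengths
$1,y,z$ such that the angle between the two other than the $i$th has cosine
$-\sin\Psi_i$. The squared length of their sum is
\[
1+y^2+z^2-2(yz\sin\Psi_1+z\sin\Psi_2+y\sin\Psi_3)\ge0,
\]
and the theorem follows.
\end{proof}

\section{Cusp area grows}

We now bound $A$ from below. The idea is to slice the horoballs by a random
horosphere. On average, the number of horoballs it meets is proportional to $A$,
and the number of edges of type $j$ between them is proportional to
$2\pi/e_j^2$. Sparseness tells us which edges to discard to get a forest, and a
forest has no more edges than vertices. The averaging is the unfolding familiar
from Siegel's mean value formula.

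Let $\mu$ be $2/\pi$ times Lebesgue measure on $\CC^2$. For an edge
$f_j=\{u,v\}$ as in the definition of sparseness, put
\[
U_j=\{\xi\in\CC^2:\ |\det(\xi,u)|<1,\ |\det(\xi,v)|<1\}.
\]
The coordinates $x=\det(\xi,u)$ and $x'=\det(\xi,v)$ identify $U_j$ with a product
of two unit disks, and show that $\mu(U_j)=2\pi/e_j^2$.

\begin{theorem}[Bounding cusp area]\label{area}
If $N$ is $n$--sparse, $R>0$ and $4(R+1)^2/\pi\le n$, then
\[
A\ge\mu(U_1\cup\dots\cup U_k)-48\pi/R .
\]
\end{theorem}

\begin{proof}
Let $G=\mathrm{PSL}_2\CC$, and fix a square $Q\subset\CC$ of side $R$. For almost
every $h\in G$, no $hv$ is centered at $\infty$. Call $v$ \emph{large} if $hv$ has
diameter greater than $1$. Writing $\xi=h^{-1}(1,0)$, this says that
$|\det(\xi,v)|<1$. Call $v$ \emph{visible} if it is large and the center of $hv$
lies in $Q$. These centers are more than $1$ apart, so at most
$4(R+1)^2/\pi\le n$ vertices are visible.

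\emph{Keep} the edge $\gamma f_j$ if both its ends are visible and there is no
$i<j$ for which both ends of $\gamma f_i$ are large. Two edges $\gamma f_i$ and
$\gamma f_j$ with $i\ne j$ are never both kept. A cycle of kept edges would have
length at most $n$, so by sparseness there is none. Hence the number of kept
edges is at most the number of visible vertices.

Both numbers depend only on $h\Gamma$, and we integrate them over $G/\Gamma$. The
fibers of $h\mapsto\pm\xi$ are the orbits under left multiplication by the
translations of $\CC$. So the bi-invariant Haar measure may be taken to be
$d\mu(\xi)$ times euclidean area along the fibers. (All our sets are symmetric
under $\xi\mapsto-\xi$, and we measure them in $\CC^2$.) Moving along a fiber
translates all the centers and preserves the diameters.

The integral of the number of visible vertices unfolds to the measure of the set
of $h\in G/P$ for which $B$ is visible. Now $B$ is large when $|\xi_2|<1$, and
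$P$ acts by $\xi_1\mapsto\xi_1+p\xi_2$, where $p$ runs over a lattice of area
$A$. So this integral is
\[
R^2\cdot\frac2\pi\int_{|\xi_2|<1}A|\xi_2|^2=R^2A .
\]
The integral of the number of kept edges of type $j$ unfolds to the measure of
the set of $h\in G$ for which $f_j$ is kept. This is
\[
\int_{U_j\setminus\bigcup_{i<j}U_i}\area\big(Q\cap(Q+\delta)\big)\,d\mu(\xi),
\]
where $\delta$ is the difference of the centers of the ends of $hf_j$. The
integrand is at least $R^2-2R|\delta|$, and $|\delta|=e_j/|xx'|$. The mean of
$1/|x|$ over the unit disk is $2$, so
$\int_{U_j}|\delta|\,d\mu=8\pi/e_j\le8\pi$. Sum over $j\le k\le3$ and divide by
$R^2$.
\end{proof}

We do not know where the edges $f_j$ lie relative to one another. But they are
distinct, and this keeps the sets $U_j$ from overlapping too much.

\begin{lemma}[Overlaps]\label{overlap}
Put $a(t)=\frac{2\pi}{3}+\sqrt3+\big(\frac{4\pi}{3}+\frac{\sqrt3}{2}\big)t$.
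\begin{enumerate}
\item If $k\ge2$, then $\mu(U_1\cup U_2)\ge a(1/e_2^2)$.
\item If $k=3$, then
$\mu\big(U_3\setminus(U_1\cup U_2)\big)\ge(2-e_3^2)^3/(3e_3^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_j=\{u,v\}$, and regard the coordinates $x,x'$ on $U_j$ as independent
uniform points of the unit disk. For $i<j$, the edge $f_i$ has an end $w$ other
than $u$ and $v$. Expanding $w$ in the basis $u,v$ gives
\[
|\det(\xi,w)|=|bx+b'x'|/e_j,\qquad |b|=\lambda(w,v)\ge1,\quad
|b'|=\lambda(w,u)\ge1,
\]
for constants $b,b'$. So $\xi\notin U_i$ whenever $|bx+b'x'|\ge e_j$.

(1) The area of intersection of two disks does not increase as their centers
move apart. Conditioning on $x$, and then on $x'$, we see that
$\Pr(|bx+b'x'|\ge e_2)\ge\Pr(|x+x'|\ge e_2)$. The density of $x+x'$ at a point of
modulus $r\le2$ is $\kappa(r)/\pi^2$, where
$\kappa(r)=2\arccos\frac r2-\frac r2\sqrt{4-r^2}$ is the area common to two unit
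disks at distance $r$. We have $\kappa(1)=\frac{2\pi}3-\frac{\sqrt3}2$ and
$\kappa'(r)=-\sqrt{4-r^2}$. Integration by parts gives
$\Pr(|x+x'|\ge1)=3\sqrt3/(4\pi)$. Since $\kappa$ is decreasing,
\[
\Pr(|x+x'|\ge e_2)\ge\frac{3\sqrt3}{4\pi}-\frac{(e_2^2-1)\kappa(1)}{\pi}.
\]
Multiplying by $\mu(U_2)=2\pi/e_2^2$ and adding $\mu(U_1)=2\pi$ gives (1).

(2) Fix $p=|x|$ and $p'=|x'|$ such that $c=(p^2+p'^2-e_3^2)/2$ is positive. Note
that $c\le\min(p,p')/2$. The function $s^2+s'^2-2css'$ is convex, and both its
partial derivatives are non-negative at $(p,p')$. So for $s\ge p$ and $s'\ge p'$
it is at least
\[
p^2+p'^2-2cpp'\ge p^2+p'^2-2c=e_3^2 .
\]
Take $s=|bx|$ and $s'=|b'x'|$. It follows that $|bx+b'x'|\ge e_3$ unless the
angle between $bx$ and $-b'x'$ has cosine greater than $c$. This angle is
uniformly distributed, so the exception has probability
$\frac1\pi\arccos c\le\frac12-\frac c\pi$. Applying this for $i=1$ and $i=2$, we
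find that $\xi\notin U_1\cup U_2$ with conditional probability at least $2c/\pi$.
Finally $p^2$ and $p'^2$ are uniform in $[0,1]$, so the mean of $\max(2c,0)$ is
$(2-e_3^2)^3/6$. Multiply by $\mu(U_3)/\pi=2/e_3^2$.
\end{proof}

\section{Bounds on exceptional slopes}

We can now compare length with area. Put $v_0=10^{10^{11}}$. We have made no
attempt to keep this constant small.

\begin{theorem}[Slopes in large volume]\label{normalized}
If $\vol(N)>v_0$, then every exceptional slope satisfies $l(\alpha)^2<4A$. Any
two exceptional slopes have $\Delta(\alpha,\beta)\le3$.
\end{theorem}

\begin{proof}
Take $n=10^9$ and $R=25000$. Then $(6n)^{2n}<v_0$, so $N$ is $n$--sparse by
Theorem \ref{sparse}. Put $\mu_0=\mu(U_1\cup\dots\cup U_k)$. Theorem \ref{area}
gives $A\ge\mu_0-0.007$. We claim that $y$ and $z$ can be chosen as in Theorem
\ref{length} so that
\[
q=\Big(\frac{1+y^2+z^2}{yz}\Big)^2\quad\text{satisfies}\quad q\le\mu_0-0.01 .
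\]
Put $t=1/e_2^2$, and note that $a(t)\ge3.8264+5.0548\,t$.

If $e_2^2\ge2$, take $y=z=\sqrt2$. Then $q=6.25$ and $\mu_0=2\pi>6.28$.

In the three remaining cases $k\ge2$, and $\mu_0\ge a(t)$ by Lemma
\ref{overlap}. In each of them $q$ will be a convex function of $t$, so it is
enough to check the ends of the range.

If $6/5\le e_2^2<2$, take $y=z=e_2$, so that $q=(2+t)^2$. At $t=1/2$ we have
$q=6.25$ and $a(t)>6.35$. At $t=5/6$ we have $q<8.0278$ and $a(t)>8.0387$.

If $e_2^2<6/5\le e_3^2$, take $y=e_2$ and $z^2=6/5$, so that
$q=\frac56\big(\frac{121}{25}t+\frac{22}{5}+\frac1t\big)$. At $t=5/6$ the values
are as before. At $t=1$ we have $q<8.54$ and $a(t)>8.88$.

If $e_3^2<6/5$, take $y=z=e_2$, so that $q=(2+t)^2$ with $5/6<t\le1$. Now $k=3$,
and Lemma \ref{overlap} gives $\mu_0\ge a(t)+32/225>a(t)+0.14$. At $t=5/6$ this
is more than enough. At $t=1$ we have $q=9$ and $a(t)+0.14>9.02$.

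This proves the claim. In all cases $q\le9$, so by Theorem \ref{length}
\[
\frac{l(\alpha)^2}{4}\le\Big(\sqrt q+\frac{36}{n}\Big)^2<q+0.001
<\mu_0-0.007\le A .
\]
For two exceptional slopes,
$\Delta(\alpha,\beta)\,A\le l(\alpha)\,l(\beta)<4A$.
\end{proof}

For bounded volume we need some known results. Let $M$ be an orientable
hyperbolic $3$--manifold of finite volume with at least two cusps, one of them
distinguished. Call a slope on that cusp exceptional if filling it, and no other
cusp, gives a non-hyperbolic manifold. Gordon and Wu
\cite[Theorem 1.1 and Corollary 1.4]{GW} show that two exceptional slopes have
$\Delta\le3$, unless $M$ is one of four two-cusped manifolds
$M_1,M_2,M_3,M_{14}$. The first three are the complements of the Whitehead link,
the $3/10$ two-bridge link and the Whitehead sister link. The largest $\Delta$ is
$5$ for $M_3$, and $4$ for the others.

A set of slopes with pairwise $\Delta\le4$ has at most six elements, by
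\cite[Lemma 8.2]{A1} with the prime $5$. The manifold $M_3$ has exactly six
exceptional slopes on each cusp \cite[Appendix A]{MP}. So every such $M$ has at
most six exceptional slopes, which is a theorem of Lee \cite{Lee}.

\begin{theorem}[Six exceptional slopes]\label{six}
All but finitely many one-cusped orientable hyperbolic $3$--manifolds $N$ of
finite volume have the following properties.
\begin{enumerate}
\item $N$ has at most six exceptional slopes.
\item Any two exceptional slopes have $\Delta\le3$, unless $N$ is obtained by
filling one cusp of $M_1$, $M_2$, $M_3$ or $M_{14}$.
\item Any two exceptional slopes have $\Delta\le4$, unless $N$ is obtained by
filling one cusp of the Whitehead sister link complement.
\end{enumerate}
There is an algorithm which lists the manifolds with more than six exceptional
slopes.
\end{theorem}

\begin{proof}
If $\vol(N)>v_0$, then Theorem \ref{normalized} gives $\Delta\le3$, and so all
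three properties hold. For $\vol(N)\le v_0$ we argue as in \cite[\S4]{A2}.

Call $M$ a \emph{parent} of $N$ if it is the complement in $N$ of a possibly
empty union of disjoint simple closed geodesics. The cusp of $M$ coming from $N$
is distinguished. Parents are hyperbolic \cite{Ko}. By the theorem of
J{\o}rgensen and Thurston \cite[Chapter 5]{Th}, there is a finite set of manifolds
containing a parent of every $N$ of volume at most $v_0$.

We claim that, for fixed $M$, all but finitely many $N$ with parent $M$ have a
parent $M'$ with at least two cusps such that every exceptional slope of $N$ is
exceptional for $M'$. Properties (1)--(3) then follow from the results quoted
above.

We induct on the number of cusps of $M$. If there is one, then $N=M$. Otherwise,
fix disjoint horocusps in $M$. Let $E$ be the set of slopes of length at most $6$
on the distinguished cusp. Fix disjoint horocusps also in each hyperbolic
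$M(\alpha)$ with $\alpha\in E$. Let $S$ be the finite set of slopes on the other
cusps which have length at most $6$ in $M$ or in one of these $M(\alpha)$.

The $6$--theorem \cite{L}, with geometrization, says that filling disjoint
horocusps along slopes longer than $6$ gives a hyperbolic manifold. So if the
filling which produces $N$ from $M$ uses no slope of $S$, then $N(\alpha)$ is
hyperbolic whenever $\alpha\notin E$ or $M(\alpha)$ is hyperbolic. In this case we
take $M'=M$. If the filling uses $s\in S$, then $M(s)$ is a parent of $N$ with
fewer cusps. There are finitely many such $M(s)$, and the claim follows by
induction.

As explained in \cite[\S5]{A2}, one can compute a finite set of parents for a
given volume bound, decide hyperbolicity, and find the short slopes. Since $v_0$
is explicit, the induction then produces a finite list containing every $N$ with
more than six exceptional slopes. For each manifold on the list, test its slopes
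of length at most $6$.
\end{proof}

The number six cannot be lowered, since infinitely many fillings of one cusp of
$M_3$ have six exceptional slopes \cite{MP}. Theorem \ref{six} does not name the
finitely many manifolds with more. Eleven are known, and they are conjectured to
be the only ones \cite{G,D}. Nor does it settle Gordon's conjecture \cite{G} that
just four manifolds have exceptional slopes with $\Delta>5$. The first conjecture
is now a finite problem, as the second has been since \cite{A2}, but $v_0$ is far
too large for the algorithm to be run. It would also be interesting to know
whether $3$ can be replaced by $2$ in Theorem \ref{normalized}.

\begin{thebibliography}{99}

\bibitem{A1} I. Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. 4
(2000) 431--449.

\bibitem{A2} I. Agol, \emph{Bounds on exceptional Dehn filling II}, Geom. Topol.
14 (2010); arXiv:0803.3088.

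\bibitem{ACCS} J. Anderson, R. Canary, M. Culler, P. Shalen, \emph{Free Kleinian
groups and volumes of hyperbolic $3$--manifolds}, J. Differential Geom. 43
(1996).

\bibitem{BE} B. Bowditch, D. Epstein, \emph{Natural triangulations associated to
a surface}, Topology 27 (1988).

\bibitem{D} N. Dunfield, \emph{A census of exceptional Dehn fillings},
arXiv:1812.11940.

\bibitem{GH} D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston, A. Yarmola,
\emph{Hyperbolic $3$--manifolds of low cusp volume}, arXiv:2109.14570.

\bibitem{G} C. Gordon, \emph{Dehn filling: a survey}, Banach Center Publ. 42
(1998).

\bibitem{GW} C. Gordon, Y.-Q. Wu, \emph{Toroidal Dehn fillings on hyperbolic
$3$--manifolds}, Mem. Amer. Math. Soc. 194 (2008); arXiv:math/0512038.

\bibitem{HP} N. Hoffman, J. Purcell, \emph{Geometry of planar surfaces and
exceptional fillings}, arXiv:1504.01471.

\bibitem{H} J. Howie, \emph{On locally indicable groups}, Math. Z. 180 (1982).

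\bibitem{JL} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, \emph{The strong Atiyah
and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376
(2020); arXiv:1810.12135.

\bibitem{K} R. Kirby (editor), \emph{Problems in low-dimensional topology}, in:
Geometric Topology (Athens, GA, 1993), Amer. Math. Soc. (1997).

\bibitem{Ko} S. Kojima, \emph{Isometry transformations of hyperbolic
$3$--manifolds}, Topology Appl. 29 (1988).

\bibitem{L} M. Lackenby, \emph{Word hyperbolic Dehn surgery}, Invent. Math. 140
(2000).

\bibitem{LM} M. Lackenby, R. Meyerhoff, \emph{The maximal number of exceptional
Dehn surgeries}, Invent. Math. 191 (2013); arXiv:0808.1176.

\bibitem{Lee} S. Lee, \emph{Exceptional Dehn fillings on hyperbolic
$3$--manifolds with at least two boundary components}, Topology 46 (2007).

\bibitem{MP} B. Martelli, C. Petronio, \emph{Dehn filling of the ``magic''
$3$--manifold}, Comm. Anal. Geom. 14 (2006); arXiv:math/0204228.

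\bibitem{Mi} I. Mineyev, \emph{Submultiplicativity and the Hanna Neumann
conjecture}, Ann. of Math. 175 (2012).

\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds},
Princeton lecture notes (1980).

\end{thebibliography}

\end{document}
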